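\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\ez}{\e\Z^N}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ts}{\mathsf{s}}
\newcommand{\tr}{\mathsf{t}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
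\DeclareMathOperator{\exc}{exc}
\numberwithin{equation}{section}

\title[Diffusion/redistancing for partitions]{Convergence of discrete diffusion/redistancing schemes for the mean curvature flow of partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a fully discrete diffusion/redistancing algorithm for the mean curvature flow of partitions. We prove that it converges, with an explicit rate in the Hausdorff distance, as long as the exact flow is regular. Triple junctions are allowed in every dimension, and quadruple points in dimension three. The time step $h$ and the space step $\e$ need only satisfy $h\ge\e^{2-\sigma}$ for some $\sigma>0$. The proof rests on a maximum principle for the linearization of the scheme at a junction.
\end{abstract}
\maketitle

\section{Introduction}
We prove the convergence of a simple algorithm for the mean curvature flow of a partition of $\R^N$. At each step, one computes the distance function to each phase on the grid $\ez$, diffuses it for a time $h$, and assigns each point to the phase whose diffused distance is the smallest.

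With signed distances, this is the method of Esedo\u{g}lu, Ruuth and Tsai \cite[Sec.~5.3]{ERT}, which was used in \cite{EES09,EES11} for large-scale simulations of grain growth in two and three dimensions. Its advantage over the thresholding scheme of \cite{MBO} is that distance functions locate the interfaces between the grid points. For two phases the method goes back to \cite{KN}. In that case it was analyzed in continuous space in \cite{IK}, and Chambolle, De Gennaro and Morini \cite{CDM} proved the convergence of a fully discrete version. These proofs rely on the comparison principle, which is lost as soon as three phases meet. A scheme for partitions, based on unsigned distances, is proposed in \cite[Sec.~8.3]{CDM}, where its convergence is left open.

Our main result, Theorem~\ref{th:main}, covers both the signed and the unsigned schemes, with distances measured to a piecewise multilinear reconstruction of the phases. For a smooth flow with triple junctions, in any dimension, the Hausdorff distance between the computed and the exact phases is at most
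\[
C_\beta\, h^{-\beta/2}\Big(\sqrt h+\frac{\e^2}{h}\Big)\qquad\text{for every small }\beta>0.
\]
In $\R^3$ we also allow quadruple points, so that all the junctions permitted by Plateau's laws are included. At such points one can only expect the flow to be $C^{1,\alpha}$, and $\sqrt h$ is replaced by $h^{\alpha/2}$. Nothing is assumed about the discrete solutions after the initial time. The admissible steps include $\e^{2-\sigma}\le h\ll\e$, a regime in which a smooth interface crosses a vanishing fraction of a cell at each step.

To our knowledge, no convergence proof was available for these schemes in the presence of a junction, even in the plane and in continuous space. Nor do we know of a published error estimate, for any approximation of the flow, which allows quadruple points. The closest results concern other methods. Thresholding has a variational structure \cite{EO}, from which Laux and Otto \cite{LO} deduced convergence to weak solutions, assuming that the energies converge. For vectorial Allen--Cahn equations with suitable potentials, Fischer and Marveggio \cite{FM} obtained a rate of convergence to smooth flows with triple junctions. Laux and Takasao \cite{LT} recently proved unconditional convergence of such a system to a Brakke flow, for all times and without a rate. Error estimates for a parametric approximation of a planar triod are in \cite{PS}. Let us also recall that distance-based schemes can converge to a wrong motion of the junctions, as was observed in \cite{ZEG} for the Voronoi implicit interface method with unequal surface tensions.

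Since no energy is known for the present scheme, its stability must have another source. Flat junctions are stationary by symmetry. We linearize the scheme at such a junction, and we collect in one vector the displacements of the interface at all the images of a point under the symmetry group. It turns out that the length of this vector satisfies a maximum principle, for every radially non-increasing kernel (Proposition~\ref{prop:max}). We deduce that the only ancient solutions of the linearized scheme with moderate growth are rigid motions. A blow-up argument then shows that, at every point and at every scale down to $\sqrt h$, the discrete solution stays close to a rigid image of the exact one. The error estimate follows from this.

Several tools are borrowed from regularity theory. The improvement of an approximation by compactness follows \cite{Caf,Sav}, and the passage from a continuous to a discrete Liouville theorem follows \cite{AL}. The treatment of a triple junction by odd and even reflections is classical, see \cite{Sim}, and the Jacobi fields of the tetrahedral cone are studied in \cite{CES}.

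In Section~\ref{sec:algo} we describe the algorithm and state the theorem. Section~\ref{sec:lin} deals with the linearized scheme, and Section~\ref{sec:conv} with the convergence proof. Section~\ref{sec:concl} discusses what remains open. A quadrature estimate is proved in the appendix.

\section{An algorithm for partitions}\label{sec:algo}

\subsection{Diffusion and redistancing}
Let $N\ge2$. We fix a non-negative, radially non-increasing kernel $K$ in the Schwartz class, with $\int K=1$ and $\int|x|^2K=2N$. The main example is the heat kernel at time $1$. We let
\[
K_h=h^{-N/2}K(\cdot/\sqrt h),\qquad K^\e_j=K_h(j)\Big/\sum_{j'\in\ez}K_h(j')\quad(j\in\ez).
\]
Given $u:\R^N\to\R$ of polynomial growth, we denote by $\cA u$ the piecewise multilinear interpolation of the grid function $i\mapsto\sum_jK^\e_{i-j}u(j)$. The operator $\cA$ is linear and order preserving, and it leaves affine functions unchanged. The following lemma is proved in Appendix~\ref{app}.

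\begin{lemma}\label{lem:quad}
Assume that $\e^2/h$ is small enough, and let $x\in\R^N$.
\begin{enumerate}
\item $\cA[\,|\cdot-x|^i](x)\le C_ih^{i/2}$ for $i\in\N$, and $\cA[(\cdot-x)\otimes(\cdot-x)](x)=2h\,\mathrm{Id}+O(\e^2)$.
\item If $u$ is the difference of two convex $2$-Lipschitz functions, and is affine in $B_\varrho(x)$ for some $\varrho\ge0$, then
$|\cA u(x)-K_h*u(x)|\le C\e^2/(\sqrt h+\varrho)$.
\end{enumerate}
\end{lemma}

By a \emph{partition} we mean a family $E=(E_1,\dots,E_L)$ of closed sets which cover $\R^N$, where $L\ge2$. We fix $\lambda\in[0,1]$ and set
\[
d^E_\ell=\dist(\cdot,E_\ell)-\lambda\dist\Big(\cdot,\bigcup_{m\ne\ell}E_m\Big).
\]
Given $E^0$ and a tolerance $\zeta\ge0$, a solution of the scheme is any sequence of partitions such that
\begin{equation}\label{eq:scheme}
E^{k+1}_\ell\subset\big\{x:\ \cA d^{E^k}_\ell(x)\le\cA d^{E^k}_m(x)+\zeta\ \text{ for all }m\big\}.
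\end{equation}
The basic choice is equality, with $\zeta=0$. The general form allows for any rule for breaking ties, and for errors up to $\zeta/2$ in the computed distances. Only the values of the distances on the grid are used. The choice $\lambda=1$ gives the signed distances of \cite{ERT,EES09}, and $\lambda=0$ the unsigned ones of \cite[Sec.~8.3]{CDM}.

\subsection{Cones and regular flows}
Let $p\in\{1,2,3\}$, or $p=4$ and $N=3$. We identify $\R^N$ isometrically with the space of points $y=(y^1,\dots,y^p;z)\in\R^p\times\R^{N+1-p}$ such that $\sum y^\ell=0$. A \emph{cone with $p$ phases} is, up to a rigid motion and a change of labels, the partition
\[
\cC_\ell=\{y:\ y^\ell=\min\nolimits_m y^m\},\qquad\ell=1,\dots,p,
\]
the other phases being empty. Its \emph{sheets} are the sets $\Sigma_{\ell m}=\cC_\ell\cap\cC_m$, and its \emph{spine} is $\{y^1=\dots=y^p\}$. The interface is a hyperplane for $p=2$, three half-hyperplanes meeting at $120^\circ$ for $p=3$, and the tetrahedral cone for $p=4$. We set
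\[
\rho_{\ell m}(y)=(y^\ell-y^m)/\sqrt2,\qquad\nu_{\ell m}=\nabla\rho_{\ell m}.
\]
Then $|\nu_{\ell m}|=1$ and $\nu_{\ell j}\cdot\nu_{\ell m}=1/2$ for distinct $\ell,j,m$. By lowering the coordinate $y^\ell$ relative to the others, one sees that
\begin{equation}\label{eq:distcone}
\dist(y,\cC_\ell)\le\sqrt2\,\rho_{\ell m}(y)\qquad\text{for }y\in\cC_m.
\end{equation}

\begin{definition}\label{def:flow}
Let $\alpha\in(0,1]$. A family $\bar E(t)$, $t\in[0,T]$, of $\Z^N$-periodic partitions with non-empty phases is a \emph{regular flow of exponent $\alpha$} if the following holds.
\begin{itemize}
\item[(a)] Near each point of $\R^N\times[0,T]$ one has $\bar E(t)=\Phi_t(\cC)$, where $\cC$ is a cone and the $\Phi_t$ are local $C^1$ diffeomorphisms. If $\cC$ has at most three phases, $\Phi_t(y)$ is smooth in $(y,t)$.
\item[(b)] If $\cC$ has four phases, $\Phi_t(y)$ is smooth for $y\ne0$, and
\begin{gather*}
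|\nabla\Phi_t(y)-\nabla\Phi_{t'}(y')|\le C(|y-y'|^2+|t-t'|)^{\frac\alpha2},\qquad|\Phi_t(y)-\Phi_{t'}(y)|\le C|t-t'|^{\frac{1+\alpha}2},\\
|\partial_t^i\nabla^j\Phi_t(y)|\le C_{ij}|y|^{1+\alpha-2i-j}\qquad\text{for }2i+j\ge2.
\end{gather*}
\item[(c)] The sheets $\bar E_\ell(t)\cap\bar E_m(t)$ move by mean curvature, and meet at $120^\circ$ along the triple junctions.
\end{itemize}
\end{definition}

If there are no quadruple points, these are the classical smooth solutions and we take $\alpha=1$. For their existence see \cite{BR,MNT} in the plane and \cite{DGK,SW} in higher dimension. Condition (b) is the parabolic form of the $C^{1,\alpha}$ regularity of soap films \cite{Tay}, together with the higher order bounds dictated by scaling. Our main result is the following.

\begin{theorem}\label{th:main}
Let $\bar E$ be a regular flow of exponent $\alpha$ on $[0,T]$, and let $0<\beta<\min\{\alpha,1/2\}$. There exist $c,C>0$, depending only on $\bar E,K,\lambda,\beta$, with the following property. Assume that $h\le1$,
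\[
\mu:=h^{\alpha/2}+\frac{\e^2+\zeta}{h}\le c\,h^{\beta/2},
\]
and $E^0_\ell\subset\bar E_\ell(0)+\overline B_{\mu\sqrt h}$ for all $\ell$. Then every solution of \eqref{eq:scheme} satisfies
\[
\dist_{\mathcal H}\big(E^k_\ell,\bar E_\ell(kh)\big)\le C\mu\,h^{-\beta/2}\qquad\text{for all $\ell$ and all }k\le T/h,
\]
where $\dist_{\mathcal H}$ is the Hausdorff distance. In particular, for $\zeta=0$ and any $\sigma>0$, the scheme converges as $h,\e\to0$ with $h\ge\e^{2-\sigma}$.
\end{theorem}

For $\alpha=1$, $\zeta=0$ and $h=\e^{4/3}$, the error is $O(\e^\gamma)$ for every $\gamma<2/3$.

\section{The linearized scheme on a cone}\label{sec:lin}
In this section $\cC$ is a cone with $p\ge2$ phases in the coordinates above, and $d_\ell=d^\cC_\ell$.

\subsection{Stationarity and linearization}
The function $d_\ell$ is convex, being a convex combination of the distance and the signed distance to a convex set. Outside a closed null set it is $C^1$, the point $y$ has a unique nearest point $\pi_\ell y$ on $\partial\cC_\ell$, and
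\[
\nabla d_\ell(y)=\sum_{j\ne\ell}\theta_{\ell j}(y)\,\nu_{\ell j},\qquad\theta_{\ell j}\ge0,
\]
where $\theta_{\ell j}(y)=0$ unless $\pi_\ell y\in\Sigma_{\ell j}$. Outside $\cC_\ell$ this is a unit vector, so that $\sum_j\theta_{\ell j}\ge1$. Hence $\partial_{\nu_{\ell m}}(d_\ell-d_m)\ge1/2$ almost everywhere. Moreover, $d_\ell-d_m$ is odd under the reflection across $\{\rho_{\ell m}=0\}$. Therefore, for every $\tau>0$,
\begin{equation}\label{eq:nondeg}
K_\tau*(d_\ell-d_m)=0\ \text{ on }\{\rho_{\ell m}=0\},\qquad\omega_{\ell m}:=\partial_{\nu_{\ell m}}K_\tau*(d_\ell-d_m)\ge\tfrac12\ \text{ in }\R^N.
\end{equation}

A \emph{displacement} is a family $\phi$ of continuous functions $\phi_{\ell m}=-\phi_{m\ell}$ on the sheets $\Sigma_{\ell m}$, of polynomial growth, such that $\phi_{\ell m}+\phi_{mj}+\phi_{j\ell}=0$ where three phases meet. Thus at each point $\xi$ of the interface there is a vector $X$ with $\phi_{\ell m}(\xi)=X\cdot\nu_{\ell m}$ for all the sheets through $\xi$. We define
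\[
\cD_\ell\phi(y)=\sum_{j\ne\ell}\theta_{\ell j}(y)\,\phi_{\ell j}(\pi_\ell y),\qquad(\cL_\tau\phi)_{\ell m}=\frac{K_\tau*(\cD_\ell\phi-\cD_m\phi)}{\omega_{\ell m}}\quad\text{on }\Sigma_{\ell m}.
\]
By symmetry, $\omega_{\ell m}(\xi)$ is the same for all the sheets through $\xi$, so that $\cL_\tau\phi$ is again a displacement. We will see in Section~\ref{sec:conv} that $\cL_\tau$ is the linearization of the scheme.

A \emph{rigid field} is an affine vector field $X$ with skew-symmetric gradient. We denote by $\cJ$ the space of the corresponding displacements $q_{\ell m}=X\cdot\nu_{\ell m}$. Since $y-\pi_\ell y$ is parallel to $\nabla d_\ell(y)$, we have $\cD_\ell q=X\cdot\nabla d_\ell$. Since $K$ is radial, the convolution commutes with $X\cdot\nabla$. By \eqref{eq:nondeg} it follows that
\begin{equation}\label{eq:rigid}
\cL_\tau q=q\qquad\text{for all }q\in\cJ.
\end{equation}
If $p=4$, a rigid field which is tangent to all the sheets vanishes at the origin and on the four triple lines, and hence is zero.

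Let $a$ denote the distance to the spine. If $p=3$, each sheet has coordinates $(a,z)$, $a\ge0$. We then regard
\[
\phi^1=\phi_{12},\quad\phi^2=\phi_{23},\quad\phi^3=\phi_{31},\quad\bar\phi=\tfrac13(\phi^1+\phi^2+\phi^3)
\]
as functions of $(a,z)$. We have $\phi\in\cJ$ if and only if $\bar\phi$ is a multiple of $a$ and each $\phi^i-\bar\phi$ is an affine function of $z$. The first part corresponds to a rotation about the spine, the second to translations and tilts of the spine. We use the same notation locally, near a triple line of the cone with four phases.

\subsection{A maximum principle}
Let $p\in\{3,4\}$. The symmetric group $\mathfrak S_p$ acts on $\R^N$ by $(\sigma y)^{\sigma(\ell)}=y^\ell$, and the interface is the union of the images of
\[
W=\{y^1=y^2\le y^3\le\dots\le y^p\}.
\]
To a displacement $\phi$ we associate the function $\widehat\phi:W\to\ell^2(\mathfrak S_p)$ defined by
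\[
\widehat\phi(\xi)(\sigma)=\phi_{\sigma(1)\sigma(2)}(\sigma\xi).
\]

\begin{proposition}[Maximum principle]\label{prop:max}
There is a positive linear operator $P_\tau$, acting on functions on $W$, with $P_\tau1=1$ and the following properties.
\begin{enumerate}
\item $|\widehat{\cL_\tau\phi}|\le P_\tau|\widehat\phi|$ for every displacement $\phi$.
\item For $x\in W$ and $i\in\N$,
\[
P_\tau[\,|\cdot-x|^i](x)\le C_i\tau^{i/2},\qquad P_\tau a\ge a,\qquad P_\tau[(a-a(x))^2](x)\ge c\tau.
\]
\item If $p=3$, then $P_\tau z=z$ and $(\cL_\tau\phi)^i=P_\tau(\phi^i-\bar\phi)+P'_\tau\bar\phi$, where $P'_\tau$ and $P_\tau-P'_\tau$ are positive operators and $P'_\tau a=a$.
\end{enumerate}
\end{proposition}

\begin{proof}
By scaling we take $\tau=1$. Let $G$ be the group of permutations which fix $1$, with identity $e$ and fundamental domain $D=\{y^2\le\dots\le y^p\}$. For almost every $y\in D$, the point $\xi=\pi_1y$ lies in $D$, since otherwise one of its reflections would be nearer to $y$. Hence $\xi\in W$. For $x\in W$ and $g\in G$ we set
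\[
\theta_j=\theta_{1j}(y),\qquad K_g=K(x-gy),\qquad c_g=\sum_{j=2}^p\theta_jK_{g\circ(2\,j)},\qquad n_g=\nu_{1g(2)}\cdot\nu_{12},
\]
where $(2\,j)$ is a transposition, and $(2\,2)=e$. Note that $n_g=1$ if $g(2)=2$, and $n_g=1/2$ otherwise.

If $\theta_j>0$ then $(2\,j)$ fixes $\xi$, so that $\cD_1\phi(gy)=\sum_j\theta_j\,\widehat\phi(\xi)(g\circ(2\,j))$. It follows that
\[
K*\cD_1\phi(x)=\int_D\sum_{g\in G}c_g\,\widehat\phi(\xi)(g)\,dy.
\]
As $(1\,2)$ fixes $x$, the same formula holds for $K*\cD_2\phi(x)$, with $\widehat\phi(\xi)$ evaluated at $(1\,2)g$. Let $(U_gv)(\sigma)=v(\sigma g)$, and let $\Pi=(\mathrm{Id}-U_{(1\,2)})/2$. The operators $U_g$ are isometries, $\Pi$ is an orthogonal projection, and $\Pi\widehat\phi=\widehat\phi$. Applying the two formulas to all the images of $\phi$ under $\mathfrak S_p$, we obtain
\begin{equation}\label{eq:folded}
\omega_{12}(x)\,\widehat{\cL_1\phi}(x)=2\int_D\sum_{g\in G}c_g\,\Pi U_g\Pi\,\widehat\phi(\pi_1y)\,dy.
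\end{equation}
If $\phi$ comes from a translation, then $\widehat\phi(\sigma)=X^{\sigma(1)}-X^{\sigma(2)}$ for some numbers $X^\ell$, and one checks that $\Pi U_g\widehat\phi=n_g\widehat\phi$. By \eqref{eq:rigid}, the operator
\[
P_1u(x)=\frac2{\omega_{12}(x)}\int_D\Big(\sum_{g\in G}c_gn_g\Big)u(\pi_1y)\,dy
\]
therefore satisfies $P_1 1=1$.

\smallskip\noindent\textit{Proof of (1).} It is enough to show that
\begin{equation}\label{eq:norm}
\Big|\sum_gc_g\,\Pi U_g\Pi\,\widehat\phi(\xi)\Big|\le\Big(\sum_gc_gn_g\Big)|\widehat\phi(\xi)|.
\end{equation}
If $p=4$ and $\xi=0$, then $\widehat\phi(\xi)$ is the vector of a translation, and equality holds. Otherwise, with $\ts=(2\,3)$, we have $c_g=\theta_2K_g+\theta_3K_{g\ts}$. Moreover $\theta_3\le\theta_2$. Indeed, if $\theta_3>0$ then $y\notin\cC_1$ and $\rho_{32}(\xi)=0$, so that $0\le\rho_{32}(y)=|y-\xi|(\theta_2-\theta_3)/2$.

Let $B=\Pi U_\ts\Pi$. If $v=\Pi v$, then $v\cdot Bv=-v\cdot U_{(1\,2)\ts}v\le|v|^2/2$, because $U_{(1\,2)\ts}$ is an isometry of order three. Thus, on the range of $\Pi$, the spectrum of $B$ lies in $[-1,1/2]$, and $\|B+\frac14\Pi\|\le\frac34$.

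Let now $u,v,w$ range over the permutations which fix both $1$ and $2$. These are $e$ and, if $p=4$, $\tr=(3\,4)$. Each remaining element of $G$ can be written uniquely as $u\ts v$. Since $U_u$ commutes with $\Pi$,
\[
\sum_gc_g\,\Pi U_g\Pi=\sum_{u,v}c_{u\ts v}\,U_u\big(B+\tfrac14\Pi\big)U_v+\sum_w\Big(c_w-\frac14\sum_{uv=w}c_{u\ts v}\Big)U_w\Pi.
\]
If the coefficients in the last sum are non-negative, the norm of this operator is at most $\sum_wc_w+\frac12\sum_{u,v}c_{u\ts v}$, which is \eqref{eq:norm}.

Here we use the monotonicity of $K$. It makes $K_g$ a non-decreasing function of $\sum_jx^{g(j)}y^j$. As $x,y\in D$, the rearrangement inequality gives $K_g\le K_e$ for all $g$. Hence $c_g\le2\theta_2K_e\le2c_e$, which settles the case $w=e$. If $p=4$, it also gives $K_{\tr\ts},K_{\ts\tr},K_{\ts\tr\ts}\le K_\tr$. Hence $c_{\tr\ts},c_{\ts\tr}\le2\theta_2K_\tr\le2c_\tr$, which settles the case $w=\tr$.

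\smallskip\noindent\textit{Proof of (2).} The upper bounds follow from $c_g\le CK(x-y)$ and $|\pi_1y-x|\le2|y-x|$. The points $y=\xi+b\nu_{12}$ with $\xi\in W$ and $b>0$ lie in $D$, and satisfy $\pi_1y=\xi$ and $c_e=K(x-y)$. Thus the measure $P_1(x,\cdot)$ dominates a fixed multiple of the surface measure on $W\cap B_c(x)$, which gives the last bound.

Next, let $q\in\cJ$ come from a non-zero infinitesimal rotation which fixes the spine. Then $|\widehat q|$ is a positive multiple of $a$. This is clear for $p=3$. For $p=4$ and $X(y)=b\times y$, we have
\[
|\widehat q(\xi)|^2=\sum_\sigma\big(b\cdot\sigma(\xi\times\nu_{12})\big)^2=8|b|^2|\xi|^2,
\]
since $\mathfrak S_4$ acts irreducibly on $\R^3$ and $\xi\perp\nu_{12}$. Hence (1) and \eqref{eq:rigid} yield $a\le P_1a$.

\smallskip\noindent\textit{Proof of (3).} The first identity holds because $K$ is even in $z$. For $p=3$, \eqref{eq:folded} reads
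\[
\omega_{12}\,(\cL_1\phi)^1=2\int_D\big[c_e\phi^1-\tfrac12c_\ts(\phi^2+\phi^3)\big](\pi_1y)\,dy.
\]
This is the claimed formula, where $P'_1$ is defined like $P_1$ with the weight $c_e-c_\ts=(\theta_2-\theta_3)(K_e-K_\ts)\ge0$ in place of $c_e+c_\ts/2$. Finally, $P'_1a=a$ by \eqref{eq:rigid}.
\end{proof}

\subsection{The linearized flow}
Let $\phi_{\ell m}(y,s)=-\phi_{m\ell}(y,s)$ be locally bounded functions on the sheets, continuous except possibly at the vertex when $p=4$. We say that $\phi$ solves the \emph{linearized flow} if it is caloric in the open sheets and if, near each triple point, the odd reflection of $\bar\phi$ and the even reflections of $\phi^i-\bar\phi$ across $\{a=0\}$ are caloric.

\begin{remark}\label{rmk:neumann}
Let $w$ be upper semicontinuous in $\{a\ge0\}$ and caloric in $\{a>0\}$. Suppose that no smooth $\varphi$ with $\partial_a\varphi<0$ touches $w$ from above on $\{a=0\}$. Then the even reflection $\tilde w$ is subcaloric. Indeed, for $\eta>0$ no smooth function touches $\tilde w+\eta|a|$ from above on $\{a=0\}$. So this function is a viscosity subsolution, and we let $\eta\to0$.
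\end{remark}

\begin{lemma}\label{lem:liouville}
If $\phi$ solves the linearized flow for $s\le0$, and $|\phi|\le C(1+|y|+\sqrt{|s|})^{3/2}$, then $\phi$ coincides with a fixed element of $\cJ$ (away from the vertex, if $p=4$).
\end{lemma}

\begin{proof}
An entire ancient caloric function with this growth is affine and independent of time. This proves the lemma for $p=2,3$.

Let $p=4$. The interface meets the unit sphere along six arcs of length $l=\arccos(-1/3)<2\pi/3$, which join four nodes. Let $u_{ij}(\vartheta)$ denote the displacement towards the left along the arc from node $i$ to node $j$, so that $u_{ji}(l-\vartheta)=-u_{ij}(\vartheta)$. The junction conditions say that $\sum_ju_{ij}(0)=0$, and that $u'_{ij}(0)=b_i$ does not depend on $j$. With these conditions $-d^2/d\vartheta^2$ is self-adjoint and non-negative, with discrete spectrum.

We compute the low eigenvalues $\gamma^2$ as in \cite{vB}. If $0<\gamma l<\pi$, then
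\[
u_{ij}'(\vartheta)=\frac{b_i\sin\gamma(l-\vartheta)+b_j\sin\gamma\vartheta}{\sin\gamma l},
\]
and the condition $\sum_ju''_{ij}(0)=0$ becomes $\sum_{j\ne i}b_j=3b_i\cos\gamma l$. This forces $\cos\gamma l=-1/3$, that is $\gamma=1$, with multiplicity three. For $\gamma=0$ the $u_{ij}$ are constant, and the multiplicity is also three. These two eigenspaces thus come from rotations and translations. All the other eigenvalues have $\gamma\ge\pi/l>3/2$.

The coefficient $f(r,s)$ of $\phi(r\,\cdot,s)$ along an eigenfunction is locally bounded and solves
\[
f_s=f_{rr}+f_r/r-\gamma^2f/r^2.
\]
If $\gamma\in\{0,1\}$, then $f(r,s)\cos\gamma\vartheta$ is caloric in the punctured plane, hence in the plane. It follows that $f$ is a constant multiple of $r^\gamma$.

If $\gamma>3/2$, we choose $\gamma'\in(3/2,\min\{\gamma,2\})$. For $\eta>0$, the function $r^{\gamma'}+(\gamma^2-\gamma'^2)|s|+\eta r^{-\gamma}$ is a supersolution in $(0,1]\times[-1,0]$. We compare it with $\pm cR^{-3/2}f(Rr,s_0+R^2s)$ and let $\eta\to0$. This gives $|f(r,s_0)|\le CR^{3/2}(r/R)^{\gamma'}$ for large $R$, so that $f=0$.
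\end{proof}

\subsection{Ancient solutions of the linearized scheme}
An \emph{ancient solution with step $\tau$} is a family of displacements such that $\phi(\cdot,s)=\cL_\tau\phi(\cdot,s-\tau)$ for all $s\in-\tau\N$.

\begin{lemma}\label{lem:homog}
Let $\phi_n$ be ancient solutions with steps $\tau_n\to0$, such that $|\phi_n|\le C(1+|y|+\sqrt{|s|})^{3/2}$. Then a subsequence converges locally uniformly to an element of $\cJ$.
\end{lemma}

\begin{proof}
We write $\tau=\tau_n$. Neighbourhoods are relative to $\{s\le0\}$, and $\limsup^*$, $\liminf_*$ denote the relaxed half-limits. By the decay of $K$, near any given point we may replace $\cC$ by the cone with the fewest phases which coincides with it there, and set $\phi_n=0$ outside a neighbourhood. This causes an error $O(\tau^2)$ in the equation.

\smallskip\noindent\textit{Step 1: the sheets.} In a ball contained in an open sheet we have $\phi_n(\cdot,s)=K'_\tau*\phi_n(\cdot,s-\tau)+O(\tau^2)$, where $K'$ is the marginal of $K$ on the hyperplane. We iterate this relation $i$ times, stopping the associated random walk when it leaves the ball. From a smaller ball, this happens with probability $O(i\tau)$ by Kolmogorov's inequality. Hence
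\[
\phi_n(\cdot,s)=(K'_\tau)^{*i}*\phi_n(\cdot,s-i\tau)+O(i\tau).
\]
By the local central limit theorem, the $L^1$ distance between $(K'_\tau)^{*i}$ and the heat kernel at time $i\tau$ tends to zero as $i\to\infty$. Fixing the time $s-i\tau$ and letting $i\tau$ vary in $[\eta,2\eta]$, we find that $\phi_n$ is within $O(\eta)+o(1)$ of an equicontinuous family, for every $\eta>0$. Thus a subsequence converges locally uniformly in the open sheets. Testing the equation against smooth functions shows that the limit $\phi$ is caloric.

\smallskip\noindent\textit{Step 2: a barrier at the spine.} Let $u_n\ge0$ be uniformly bounded functions on $W$. Suppose that they are continuous in space and satisfy
\[
u_n(\cdot,s)\le P_\tau u_n(\cdot,s-\tau)+O(\tau^2)
\]
in a closed product neighbourhood $U$ of a point $(x_0,s_0)$ of the spine. We claim that if $\theta$ is small and $u_n\to0$ uniformly in $U\cap\{\theta/2\le a\le\theta\}$, then
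\begin{equation}\label{eq:barrier}
{\limsup}^*\,u_n(x_0,s_0)\le\Lambda\theta^2,
\end{equation}
with $\Lambda$ depending only on $U$ and on the bound on $u_n$.

Indeed, let $\psi=C(|z-z_0|^2+|s-s_0|)$, with $C$ so large that $\psi\ge\sup u_n$ near the boundary of $U$ in the directions $z$ and $s$. By Proposition~\ref{prop:max}, $P_\tau a^2\ge a^2+c\tau$. Hence, for $\Lambda$ large, $v_n=u_n+\Lambda a^2-\psi$ satisfies $v_n(\cdot,s)\le P_\tau v_n(\cdot,s-\tau)-\tau$. Its maximum points in $U\cap\{a\le\theta\}$ must therefore approach $\{a=\theta\}$ or the boundary just mentioned. There $v_n\le\Lambda\theta^2+o(1)$, and \eqref{eq:barrier} follows.

\smallskip\noindent\textit{Step 3: the triple junctions.} By Proposition~\ref{prop:max}(3), the functions $u_n=(\pm\bar\phi_n-ta)^+$ satisfy the inequality of Step~2, and a bound independent of $t\ge0$. For $t$ large they vanish in $\{a\ge\theta/2\}$. As $\theta$ is arbitrary, both relaxed half-limits of $\bar\phi_n$ vanish on $\{a=0\}$.

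Next, let $w_n=\pm(\phi_n^i-\bar\phi_n)$ and $w=\limsup^*w_n$. Suppose that $\varphi$ touches $w$ strictly from above at a point of $\{a=0\}$, with $\partial_a\varphi=-2\eta<0$. Then so does $\tilde\varphi=\varphi+\eta a-\Lambda a^2$, for every $\Lambda>0$. At nearby maximum points $(x_n,s_n)$ of $w_n-\tilde\varphi$, a Taylor expansion gives
\[
-O(\tau^2)\le P_\tau\tilde\varphi(\cdot,s_n-\tau)(x_n)-\tilde\varphi(x_n,s_n)\le\partial_a\tilde\varphi\,(P_\tau a-a)(x_n)-c\Lambda\tau+C\tau,
\]
with $C$ independent of $\Lambda$. The first term on the right is non-positive, so this is absurd for $\Lambda$ large.

By Remark~\ref{rmk:neumann}, the even reflection of $\limsup^*w_n$ is subcaloric, and that of $\liminf_*w_n$ is supercaloric. They agree outside $\{a=0\}$, hence everywhere by the mean value inequalities. So the convergence is locally uniform up to the triple junctions, and $\phi$ solves the linearized flow. By Lemma~\ref{lem:liouville}, $\phi=q\in\cJ$.

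\smallskip\noindent\textit{Step 4: the vertex.} If $p=4$, we apply Step~2 to $u_n=|\widehat\phi_n-\widehat q|$, as we may by Proposition~\ref{prop:max}(1) and \eqref{eq:rigid}. Letting $\theta\to0$, we find that the convergence is uniform near the vertex too.
\end{proof}

\begin{proposition}\label{prop:liouville}
Let $\beta<1/2$. An ancient solution such that $|\phi|\le C(1+|y|+\sqrt{|s|})^{1+\beta}$ is a fixed element of $\cJ$.
\end{proposition}

\begin{proof}
Let $Q_R=B_R\times[-R^2,0]$, and let $q_R\in\cJ$ realize $m(R)=\min_{q\in\cJ}\sup_{Q_R}|\phi-q|$. If the claim fails, $R^{-3/2}m(R)$ is positive for large $R$ and tends to zero. As in \cite{Ser}, we choose $R_n\to\infty$ such that $m(R)\le2(R/R_n)^{3/2}m(R_n)$ for all $R\ge R_n$. For $R'\ge R$ we have $|q_{2R}-q_R|\le C(R'/R)\,m(2R)$ in $B_{R'}$. Summing over dyadic radii, we see that
\[
\phi_n(y,s)=(\phi-q_{R_n})(R_ny,R_n^2s)/m(R_n)
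\]
satisfies the assumptions of Lemma~\ref{lem:homog}. But its uniform distance from $\cJ$ in $Q_1$ equals $1$, a contradiction.
\end{proof}

\section{Convergence of the algorithm}\label{sec:conv}
From now on $\bar E$, $\beta$, $\mu$ and $E^k$ are as in Theorem~\ref{th:main}. By periodicity, finitely many of the charts of Definition~\ref{def:flow} describe the flow. The position of the grid will play no role.

\subsection{Comparison of partitions}
For two partitions and a set $B$, we let
\[
e(E,F;B)=\sup\{\dist(y,F_\ell):\ 1\le\ell\le L,\ y\in E_\ell\cap B\}.
\]
For a rigid motion $R$ we let $|R|_{x,r}=|Rx-x|+r\|\nabla R-\mathrm{Id}\|$. This quantity is subadditive under composition.

\begin{lemma}\label{lem:geom}
There are $c,C>0$ such that the following holds.
\begin{enumerate}
\item Let $F$ be a cone or a rigid image of some $\bar E(t)$. If $r\le c$ and $e(E,F;B_{10r}(x))\le\eta\le cr$, then $e(F,E;B_{5r}(x))\le C\eta$. If moreover $\partial F_\ell$ meets $B_r(x)$, then $|d^E_\ell-d^F_\ell|\le C\eta$ in $B_r(x)$.
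\item For each point $x$ of the interface of $\bar E(t)$ there is a cone $\cC$ such that $e(\bar E(t'),\cC;B_r(x))\le Cr^{1+\alpha}$ whenever $r\le c$ and $|t'-t|\le r^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The phases of $F$ are uniformly Lipschitz domains with disjoint interiors. So each $y\in F_\ell\cap B_{5r}(x)$ is within $C\eta$ of a point whose distance from the other phases of $F$ exceeds $\eta$. Such a point can only belong to $E_\ell$. This proves the first claim. The second follows, because the nearest points which define $d^E_\ell$ and $d^F_\ell$ in $B_r(x)$ lie in $B_{5r}(x)$.

(2) Consider a point where exactly $p$ phases meet. By the angle condition and by continuity, the unit normals there satisfy $\nu_{\ell m}+\nu_{mj}+\nu_{j\ell}=0$, so that the tangent partition is a cone. By the estimates on $\Phi$, this cone has the required property around that point, for radii up to a fixed fraction of the distance to the points where more phases meet.

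Let $x_p$ be a point nearest to $x$ where at least $p$ phases meet, and let $r_p=\min\{|x_p-x|,c\}$, with $r_p=c$ if there is no such point. Thus $0=r_2\le r_3\le r_4\le r_5=c$. We construct a cone which works for $r_p\le r\le c$ by descending induction on $p$. If $r_p$ is comparable to $r_{p+1}$, we only increase the constant. Otherwise, if $r_{p+1}$ is comparable to $c$, we take the tangent cone at $x_p$. In the remaining case, the previous cone is $Cr_{p+1}^{1+\alpha}$-close to the tangent cone at $x_p$, in a ball around $x$ of radius comparable to $r_{p+1}$. A rigid motion $S$ with $|S|_{x,r_{p+1}}\le Cr_{p+1}^{1+\alpha}$ makes the two coincide in such a ball, and preserves the estimate for larger radii.
\end{proof}

We measure the error, up to a rigid motion $R$, by
\[
\exc(R;x,k,r)=\max\big\{e\big(E^{k'},R\bar E(k'h);B_r(x)\big):\ 0\le k'\le k,\ (k-k')h\le r^2\big\}.
\]
Note that
\begin{equation}\label{eq:comp}
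\exc(SR;x,k,r)\le\exc(R;x,k,r)+|S|_{x,r}.
\end{equation}

\begin{definition}
The point $(x,k)$ is \emph{$M$-good} if there is a rigid motion $R$ such that $|R|_{x,1}\le M$ and $\exc(R;x,k,r)\le Mr^{1+\beta}$ for all $r\ge\sqrt h$.
\end{definition}

We record a consequence of Lemma~\ref{lem:geom}. Fix $\Lambda\ge1$, and let $M,r$ be small. Suppose that $\exc(R;x,k,r')\le Mr'^{1+\beta}$ for all $r'\ge r$, and that the interface of $R\bar E(kh)$ meets $B_{\Lambda r}(x)$. Let $\cC$ be the cone given by (2), for the flow $R\bar E$, at an interface point nearest to $x$. If $\partial\cC_\ell$ meets $B_{\Lambda r}(x)$ and $0\le(k-k')h\le\Lambda r^2$, then
\begin{equation}\label{eq:tail}
\big|d_\ell^{E^{k'}}(y)-d_\ell^\cC(y)\big|\le C_\Lambda\big(Mr^{1+\beta}+r^{1+\alpha}\big)\Big(1+\frac{|y-x|}r\Big)^2\qquad\text{for all }y\in\R^N.
\end{equation}
For $|y-x|\le c$ this follows from (1), in a ball of radius $C(r+|y-x|)$. For the other $y$ it follows from the Lipschitz bound on the distances.

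\subsection{Control of one step}
\begin{lemma}\label{lem:step}
There is $C_1\ge1$ with the following property. Let $M$ be small enough, and let $\mu\le Mh^{\beta/2}$. If $(x,k-1)$ is $M$-good for all $x$, then $(x,k)$ is $C_1M$-good for all $x$.
\end{lemma}

\begin{proof}
Let $\eta=Mh^{(1+\beta)/2}$, so that $h^{(1+\alpha)/2}+\e^2/\sqrt h+\zeta\le\eta$. We claim that
\begin{equation}\label{eq:speed}
\dist(y,E_\ell^{k-1})\le C\eta\qquad\text{for all }y\in E^k_\ell.
\end{equation}
We may assume that $y\in E_j^{k-1}\setminus E_\ell^{k-1}$ for some $j$. Since $\cA$ changes each distance function by at most $C\sqrt h$, \eqref{eq:scheme} gives $\dist(y,E_\ell^{k-1})\le C\sqrt h$. We can therefore use \eqref{eq:tail} at the point $(y,k-1)$, with $r=\sqrt h$. Let $\cC_m$ be a phase of the cone which contains $y$. By \eqref{eq:distcone}, \eqref{eq:nondeg}, Lemma~\ref{lem:quad}, \eqref{eq:tail} and \eqref{eq:scheme},
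\[
\dist(y,\cC_\ell)\le3K_h*(d^\cC_\ell-d^\cC_m)(y)\le3\cA\big(d_\ell^{E^{k-1}}-d_m^{E^{k-1}}\big)(y)+C\eta\le C\eta.
\]
Now \eqref{eq:speed} follows from Lemma~\ref{lem:geom}(1). In one step the exact phases move by at most $Ch^{(1+\alpha)/2}\le C\eta$. Hence the rigid motion associated with $(x,k-1)$ also works for $(x,k)$, with a larger constant.
\end{proof}

\subsection{Improvement of the approximation}
The next proposition recovers the factor lost in Lemma~\ref{lem:step}. The point is that $C_0$ does not depend on $A$.

\begin{proposition}\label{prop:improve}
There is a dimensional constant $C_0$ such that, for every $A\ge1$, the following holds for all small enough $\kappa>0$. Assume that
\[
M\le\kappa,\qquad\mu\le\kappa Mh^{\beta/2},\qquad\sqrt h\le r\le\kappa,
\]
and that all the points $(y,k')$ with $k'\le k$ are $AM$-good. Let $R$ be a rigid motion with $|R|_{x,1}\le AM$, such that
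\[
\exc(R;x,k,4r)\le M(4r)^{1+\beta},\qquad\exc(R;x,k,r')\le AMr'^{1+\beta}\quad\text{for all }r'\ge4r.
\]
Then there is a rigid motion $S$ with $|S|_{x,r}\le C_0Mr^{1+\beta}$ and $\exc(SR;x,k,r)\le Mr^{1+\beta}$.
\end{proposition}

\begin{proof}
The constant $C_0$ is found in Step~6. We argue by contradiction, along a sequence $\kappa_n\to0$ with $A$ fixed. We omit the index $n$ from $h,\e,\zeta,M,r,x,k,R$, and we pass to subsequences freely. Until Step~6, constants may depend on $A$.

\smallskip\noindent\textit{Step 1: rescaling.} Let $\delta=Mr^\beta\to0$, and let $\tau_n=h/r^2\to\tau\in[0,1]$. Since $\mu\le\kappa_n\delta$ and $r^\alpha\sqrt{\tau_n}\le h^{\alpha/2}$, we have
\begin{equation}\label{eq:small}
r^\alpha\sqrt{\tau_n}=o(\delta),\qquad(\e/r)^2+\zeta/r=o(\delta\tau_n).
\end{equation}
We write points and times as $x+ry$ and $kh+r^2s$. In the variables $(y,s)$, the flow $R\bar E$ becomes $F^n(s)$, and the discrete solution becomes $E^n(s)$, for $s\in\cT_n=\{0,-\tau_n,\dots,-k\tau_n\}$. The latter solves the scheme with parameters $\tau_n,\e/r,\zeta/r$, whose averaging operator we call $\cA_n$. The sets $\cT_n$ converge to a set $\cT$, with infimum $s_*\in[-\infty,0]$. On bounded sets, $E^n$ and $F^n$ are $O(\delta)$-close.

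The interface of $F^n(0)$ meets $B_2$, since otherwise $S=\id$ would do. Let $\cC^n$ be the rescaled cone of \eqref{eq:tail}. It is $O(r^\alpha)$-close to $F^n$ on bounded sets, and it converges locally to a cone $\cC$ with at least two phases. From now on $\ell,m$ are labels of phases of $\cC$, and $\Sigma_{\ell m}$, $\nu_{\ell m}$, $\cJ$ refer to $\cC$.

We may assume that a single chart $\Phi$ describes the flow near $(x,kh)$ for all $n$. It extends each sheet to a hypersurface without boundary, the image of a hyperplane. Let $\rho^n_{\ell m}(\cdot,s)$ be the signed distance to the extended sheet of $F^n(s)$. Then $\rho^n_{\ell m}\to\rho_{\ell m}$ and $\nabla\rho^n_{\ell m}\to\nu_{\ell m}$ in $L^\infty_{\rm loc}$. Moreover, on bounded sets,
\begin{equation}\label{eq:rho}
\max_{m\neq\ell}\rho^n_{\ell m}\le\dist(\cdot,F^n_\ell)\le C\max_{m\neq\ell}(\rho^n_{\ell m})^+.
\end{equation}

\smallskip\noindent\textit{Step 2: changing the rigid motion.} Let $k'\le k$ with $(k-k')h\le Cr^2$. Let $R'$ be rigid motions such that $|R'|_{x,1}\le CM$ and
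\[
e\big(E^{k'},R'\bar E(k'h);B_{r'}(x)\big)\le CMr'^{1+\beta}\qquad\text{for all }r'\ge r.
\]
Define $\tilde\rho^n_{\ell m}$ like $\rho^n_{\ell m}$, with $R'$ in place of $R$. We claim that, for some rigid field $X$,
\begin{equation}\label{eq:two}
q^n_{\ell m}:=(\rho^n_{\ell m}-\tilde\rho^n_{\ell m})/\delta\to X\cdot\nu_{\ell m}\qquad\text{locally uniformly in }(y,s).
\end{equation}

Let $F=R\bar E(k'h)$ and $S=R'R^{-1}$. By Lemma~\ref{lem:geom}(1), $F$ and $SF$ are $CMr'^{1+\beta}$-close in $B_{r'}(x)$, for $r\le r'\le c$. Let $\varrho=r+\min\{1,\varrho_0\}$, where $\varrho_0$ is the distance from $x$ to the quadruple points of $F$. We first show that
\begin{equation}\label{eq:S}
|S|_{x,\varrho}\le CM\varrho^{1+\beta}.
\end{equation}
Since $|S|_{x,1}\le CM$, we may assume that $\varrho\to0$. Then $S$ moves the nearest quadruple point by at most $CM\varrho^{1+\beta}$, so that $|S|_{x,\varrho}=o(\varrho)$. At the scale $\varrho$, the partitions $F$ converge in $C^1$ to a cone with four phases. If \eqref{eq:S} failed, the normalized differences $S-\id$ would converge to a non-zero rigid field tangent to all its sheets. This is impossible.

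If $\varrho/r$ is bounded, \eqref{eq:S} says that $S-\id=O(\delta)$ in the rescaled variables. Then $(S-\id)/\delta$ converges to a rigid field $X$, and \eqref{eq:two} follows from $\tilde\rho^n_{\ell m}=\rho^n_{\ell m}\circ S^{-1}$.

Suppose now that $\varrho/r\to\infty$, so that $\cC$ has two or three phases. By Definition~\ref{def:flow}, the unscaled signed distances have derivatives $\partial_t^i\nabla^j$ bounded by $C\varrho^{1+\alpha-2i-j}$ in $B_{c\varrho}(x)$, for $2i+j\ge2$. With \eqref{eq:S} this gives, on bounded sets,
\[
|\nabla^2q^n_{\ell m}|+|\partial_sq^n_{\ell m}|\le C(r/\varrho)^{1-\beta}\to0,\qquad\delta|\nabla q^n_{\ell m}|\le CM\to0.
\]
As both distances have gradients of length one, $\nabla\rho^n_{\ell m}\cdot\nabla q^n_{\ell m}=\delta|\nabla q^n_{\ell m}|^2/2=o(|\nabla q^n_{\ell m}|)$. Also, $q^n_{\ell m}$ is locally bounded on the sheet at the time index $k'$, because $F$ and $SF$ are close. It follows that $q^n_{\ell m}$ converges to an affine function $q_{\ell m}(y)$ with $\partial_{\nu_{\ell m}}q_{\ell m}=0$. This proves \eqref{eq:two} for two phases.

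For three phases, the angle condition says that $\rho^n_{12}+\rho^n_{23}+\rho^n_{31}$ vanishes with its gradient on the triple junction, and likewise for $\tilde\rho^n$. The two junctions are $O(\delta)$-close, and the second derivatives of these sums are $O(r^\alpha)$. Hence $q_{12}+q_{23}+q_{31}\equiv0$. Thus $q_{\ell m}=X\cdot\nu_{\ell m}$ for an affine field $X$ with values in the plane spanned by the normals. Since $\nabla X\,\nu\cdot\nu=0$ for the three normals, $\nabla X$ is skew-symmetric on this plane. Adding to $X$ a suitable field parallel to the spine makes it rigid.

\smallskip\noindent\textit{Step 3: the limit displacement.} For $y\in\Sigma_{\ell m}$ and $s\in\cT$, let
\[
\phi_{\ell m}(y,s)=\sup\Big\{\limsup_n\frac{\rho^n_{\ell m}(y_n,s_n)}\delta:\ s_n\in\cT_n,\ y_n\in E^n_\ell(s_n),\ (y_n,s_n)\to(y,s)\Big\}.
\]
We may assume that the hypographs of $\rho^n_{\ell m}/\delta$ over $E^n_\ell$ converge in the Kuratowski sense, so that further extractions do not change $\phi$. The function $\phi_{\ell m}$ is upper semicontinuous.

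Near a point $y$ of the open sheet, only the phases $\ell,m$ of $E^n$ are present. By connectedness, for any $s_n\to s$ there are points $y_n\in E^n_\ell(s_n)\cap E^n_m(s_n)$ which tend to $y$. Together with \eqref{eq:rho} and semicontinuity, this gives
\begin{equation}\label{eq:phi}
\phi_{\ell m}+\phi_{m\ell}\ge0,\qquad|\phi_{\ell m}|\le C(1+|y|+\sqrt{|s|})^{1+\beta}\qquad\text{on }\Sigma_{\ell m}\times\cT.
\end{equation}
If $s_*>-\infty$, we apply Step~2 with $k'=0$ and $R'=\id$. The rescaled initial error is at most $\mu\sqrt h/r=o(\delta)$. Using the same points $y_n$, we obtain $q^*\in\cJ$ such that
\begin{equation}\label{eq:init}
\phi_{\ell m}(\cdot,s_*)\ge q^*_{\ell m}\quad\text{for all }\ell\ne m,\qquad\text{with equality if }\tau>0.
\end{equation}
In the next two steps we show that $\phi$ is a fixed element of $\cJ$.

\smallskip\noindent\textit{Step 4: the case $\tau=0$.} Let $y_0\in\R^N$ and $s_0\in\cT$. We apply Step~2 to the rigid motions associated with $AM$-good points which converge to $(y_0,s_0)$ after rescaling. We find $q\in\cJ$ such that
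\begin{equation}\label{eq:jet}
\phi_{\ell m}(y,s)\le q_{\ell m}(y)+A\big(|y-y_0|+\sqrt{s_0-s}\big)^{1+\beta}
\end{equation}
for $s<s_0$, and also for $s=s_0$ if $s_0=0$. Taking $y_0=y$ and $s_0\downarrow s$ (or $s_0=s=0$), we get $\phi_{\ell m}+\phi_{m\ell}\le0$. Thus $\phi_{\ell m}=-\phi_{m\ell}$ is continuous, and equality holds in \eqref{eq:init}. Moreover, for $s_0>s_*$, \eqref{eq:jet} becomes a two-sided estimate up to $s=s_0$. At a triple point it shows that $\bar\phi=0$ and $\partial_a(\phi^i-\bar\phi)=0$, since $q$ has these properties.

We now show that $\phi_{\ell m}$ is a viscosity subsolution of the heat equation in the open sheet, by a comparison argument in the spirit of \cite{BS}. Let $\varphi$ touch it strictly from above at $(y_0,s_0)$, with $s_0>s_*$. We extend $\varphi$ so that it is constant along $\nu_{\ell m}$. There are $c_n\to0$ and $(y_n,s_n)\to(y_0,s_0)$, with $y_n\in E^n_\ell(s_n)$, such that
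\[
g=\rho^n_{\ell m}-\delta(\varphi+c_n)
\]
vanishes at $(y_n,s_n)$, and is non-positive on $E^n_\ell$ in a fixed neighbourhood of $(y_0,s_0)$.

Let $G(\cdot,s)$ be the signed distance to $\{g(\cdot,s)=0\}$. Near $(y_0,s_0)$, its derivatives $\partial_s^i\nabla^jG$ with $2\le2i+j\le4$ are $O(\gamma_n)$, where $\gamma_n=r^\alpha+\delta$. The function $(\Delta-\partial_s)\rho^n_{\ell m}$ vanishes on the sheet of $F^n$, and its gradient is $O(r^\alpha)$. Hence, at $(y_n,s_n)$ and with $\nu=\nabla G$,
\begin{equation}\label{eq:G}
\Delta G-\partial_sG=\frac{\Delta g-\nabla^2g\,\nu\cdot\nu-\partial_sg}{|\nabla g|}=\delta\,(\partial_s\varphi-\Delta\varphi)(y_0,s_0)+o(\delta).
\end{equation}

Let $u=d_\ell-d_m$, computed for the partition $E^n(s_n-\tau_n)$. Near $y_0$ there are only two phases, and the phase $\ell$ is contained in $\{G\le0\}$. Thus $u\ge(1+\lambda)G(\cdot,s_n-\tau_n)$ in a fixed ball around $y_0$. After a rigid motion of size $O(\gamma_n)$, the sheet of $\cC^n$ passes through $y_n$ with normal $\nu$. Then $u_0=d^{\cC^n}_\ell-d^{\cC^n}_m$ equals $(1+\lambda)\nu\cdot(y-y_n)$ in a fixed ball around $y_0$. We obtain, for all $y\in\R^N$,
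\[
u(y)\ge u_0(y)+(1+\lambda)\Big[\tfrac12\nabla^2G\,(y-y_n)\cdot(y-y_n)-\tau_n\partial_sG\Big]-C\gamma_n\big(|y-y_n|^3+\tau_n^{3/2}\big),
\]
with the derivatives of $G$ taken at $(y_n,s_n)$. Inside the ball this follows from Taylor's formula, and outside from \eqref{eq:tail}.

We apply $\cA_n$ at the point $y_n$. By \eqref{eq:scheme} and both parts of Lemma~\ref{lem:quad},
\[
\zeta/r\ge(1+\lambda)\tau_n(\Delta G-\partial_sG)-C(\e/r)^2-C\gamma_n\tau_n^{3/2}.
\]
We divide by $\delta\tau_n$ and use \eqref{eq:small} and \eqref{eq:G}. This gives $\partial_s\varphi\le\Delta\varphi$ at $(y_0,s_0)$.

Exchanging $\ell$ and $m$, we see that $\phi$ is caloric in the open sheets. By Remark~\ref{rmk:neumann}, it solves the linearized flow. If $s_*>-\infty$, we extend it by $q^*$ for $s<s_*$. Lemma~\ref{lem:liouville} and continuity then yield $\phi\in\cJ$.

\smallskip\noindent\textit{Step 5: the case $\tau>0$.} Now $r^\alpha=o(\delta)$ by \eqref{eq:small}, so that we may replace $F^n$ by $\cC^n$ in the definition of $\phi$. Fix $s\in\cT$ with $s>s_*$, let $s_n\in\cT_n$ tend to $s$, and set
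\[
v^n_\ell=\big(d_\ell^{E^n(s_n-\tau_n)}-d_\ell^{\cC^n}\big)/\delta.
\]
By \eqref{eq:tail}, $|v^n_\ell|\le C(1+|y|)^2$. As $K$ is in the Schwartz class, the functions $\cA_nv^n_\ell$ are locally equi-Lipschitz, and converge locally uniformly to some $V_\ell$. If $y_n\in E^n_\ell(s_n)$ tends to $y\in\Sigma_{\ell m}$, then \eqref{eq:scheme}, Lemma~\ref{lem:quad}(2) and \eqref{eq:small} give
\[
K_{\tau_n}*(d^{\cC^n}_\ell-d^{\cC^n}_m)(y_n)+\delta(V_\ell-V_m)(y)\le o(\delta).
\]
By \eqref{eq:nondeg}, this means that $\omega_{\ell m}\phi_{\ell m}(\cdot,s)\le V_m-V_\ell$. The same holds with $\ell$ and $m$ exchanged, so that by \eqref{eq:phi},
\begin{equation}\label{eq:V}
\phi_{\ell m}(\cdot,s)=(V_m-V_\ell)/\omega_{\ell m}.
\end{equation}
Together with \eqref{eq:init}, this shows that $\phi(\cdot,s)$ is a displacement for every $s\in\cT$.

It remains to identify $V_\ell$. Let $y_n\to y$, where $y$ is outside the closed null set excluded in the definition of $\cD_\ell$, and $y\notin\partial\cC_\ell$. Let $\xi=\pi_\ell y$, and let $X$ be a vector which represents $\phi(\xi,s-\tau)$ on all the sheets through $\xi$. By the definition and the continuity of $\phi$, for each $\eta>0$ there is a ball $B$ around $\xi$ such that
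\[
e\big(E^n(s_n-\tau_n),\cC^n+\delta X;B\big)\le\eta\delta\qquad\text{for large }n.
\]
For both partitions, the nearest points which determine $d_\ell(y_n)$ tend to $\xi$. By Lemma~\ref{lem:geom}(1), and since $\eta$ is arbitrary,
\[
v^n_\ell(y_n)=\frac{d_\ell^{\cC^n}(y_n-\delta X)-d_\ell^{\cC^n}(y_n)}\delta+o(1)\to-\nabla d^\cC_\ell(y)\cdot X=-\cD_\ell\phi(y,s-\tau).
\]
By dominated convergence in the Riemann sums, $V_\ell=-K_\tau*\cD_\ell\phi(\cdot,s-\tau)$. So \eqref{eq:V} reads $\phi(\cdot,s)=\cL_\tau\phi(\cdot,s-\tau)$. We conclude that $\phi\in\cJ$, by Proposition~\ref{prop:liouville} if $s_*=-\infty$, and by \eqref{eq:init} and \eqref{eq:rigid} otherwise.

\smallskip\noindent\textit{Step 6: conclusion.} We know that $\phi_{\ell m}=X\cdot\nu_{\ell m}$ for a rigid field $X$. The assumption at the radius $4r$ gives $|\phi|\le8$ in $B_4$.

Let $I$ be the set of phases of $\cC$ which meet $\overline B_1$. For distinct $\ell,m\in I$, the sheet $\Sigma_{\ell m}$ contains an $(N-1)$-dimensional disc of radius $1/2$ centred in $\overline B_3$. Indeed, $\rho_{\ell j}(0),\rho_{mj}(0)\le1$ for all $j$, and it suffices to lower the coordinates $\ell$ and $m$ until they are equal and $1/\sqrt2$ below the previous minimum. The affine function $X\cdot\nu_{\ell m}$ is constant along $\nu_{\ell m}$, so it is bounded in $B_1$ by a dimensional constant. We replace $X$ by the rigid field of least norm which gives the same functions for $\ell,m\in I$. Its flow $S_n$ at time $\delta$ then satisfies $|S_n|_{0,1}\le C_0\delta$, with $C_0$ dimensional.

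Let $y_n\in E^n_\ell(s_n)\cap B_1$ with $s_n\ge-1$, and assume that $y_n\to y\in\cC_\ell$. If $y\in\Sigma_{\ell m}$, then $\ell,m\in I$ and
\[
\rho^n_{\ell m}(S_n^{-1}y_n,s_n)=\rho^n_{\ell m}(y_n,s_n)-\delta X(y)\cdot\nu_{\ell m}+o(\delta)\le o(\delta).
\]
If $y\notin\Sigma_{\ell m}$, the left-hand side is negative for large $n$. By \eqref{eq:rho}, $\dist(y_n,S_nF^n_\ell(s_n))=o(\delta)$. In the original variables, $S_n$ therefore has both the required properties for large $n$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Let $C_2=8+C_0/(1-4^{-\beta})$ and $A=C_1C_2$, and let $\kappa$ be given by Proposition~\ref{prop:improve}. For a small $t_0>0$, to be chosen below, we set
\[
M_k=2^{kh/t_0}\,\kappa^{-1}\mu h^{-\beta/2},\qquad e_k=e\big(E^k,\bar E(kh);\R^N\big).
\]
The constant $c$ of the theorem is chosen last. It makes $h$, and $M_k$ for $kh\le T$, as small as we wish. We prove by induction that
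\begin{equation}\label{eq:ind}
e_k\le M_k\kappa^{1+\beta}\qquad\text{and}\qquad(x,k)\text{ is $C_2M_k$-good for all }x.
\end{equation}
By Lemma~\ref{lem:geom}(1), the first inequality implies the theorem.

For $k=0$ we have $e_0\le\mu\sqrt h\le\frac12M_0\kappa^{1+\beta}$, and the second claim holds with $R=\id$. Assume that \eqref{eq:ind} holds up to $k-1$, and write $M=M_k$. By Lemma~\ref{lem:step}, all the points $(x,k')$ with $k'\le k$ are $AM$-good.

\smallskip\noindent\textit{The bound on $e_k$.} Let $k'=\max\{0,k-\lceil t_0/h\rceil\}$, so that $e_{k'}\le\frac12M\kappa^{1+\beta}$. Let $y\in E^k_\ell$, let $R$ be the rigid motion associated with $(y,k)$, and set $\eta=AMt_0^{(1+\beta)/2}$. There is $\bar y\in\bar E_\ell(kh)$ with $|y-R\bar y|\le\eta$.

In a chart around $y$, let $\Psi=\Phi_{kh}\circ\Phi_{k'h}^{-1}$ and $\bar y'=\Psi^{-1}\bar y$. The map $\Psi-\id$ is bounded by $Ct_0^{(1+\alpha)/2}$, and its Lipschitz constant is at most $Ct_0^{\alpha/2}$. By Lemma~\ref{lem:geom}(1) with $r=2\sqrt{t_0}$, the point $R\bar y'$ is within $C\eta$ of $E^{k'}_\ell$. So there is $w\in\bar E_\ell(k'h)$ with $|R\bar y'-w|\le e_{k'}+C\eta$, and in particular $|\bar y'-w|\le CAM$. Since $\Psi w\in\bar E_\ell(kh)$ and
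\[
R\bar y-\Psi w=(R\bar y'-w)+(\nabla R-\mathrm{Id})(\bar y-\bar y')+(\Psi-\id)(\bar y')-(\Psi-\id)(w),
\]
we obtain $e_k\le e_{k'}+CAMt_0^{\alpha/2}$. We fix $t_0$ so that $CAt_0^{\alpha/2}\le\frac12\kappa^{1+\beta}$. The first claim in \eqref{eq:ind} follows.

\smallskip\noindent\textit{The point $(x,k)$ is $C_2M$-good.} Let $r_i=4^{-i}\kappa$ and $R_0=\id$. We have just shown that $\exc(R_0;x,k,r)\le Mr_0^{1+\beta}$ for all $r$. As long as $r_i\ge\sqrt h$, we construct $R_i=S_iR_{i-1}$ such that
\[
|S_i|_{x,r_i}\le C_0Mr_i^{1+\beta},\qquad\exc(R_i;x,k,r_i)\le Mr_i^{1+\beta}.
\]
Suppose that this has been done up to the index $i$. Then $|R_i|_{x,1}\le C_0M\sum_lr_l^\beta\le C_2M$. Given $r\ge r_i$, let $j\le i$ be the largest index with $r_j\ge r$, or $j=0$ if there is none. By \eqref{eq:comp},
\[
\exc(R_i;x,k,r)\le Mr_j^{1+\beta}+\sum_{l>j}C_0Mr_l^\beta\,r\le C_2Mr^{1+\beta}.
\]
Since $C_2\le A$, Proposition~\ref{prop:improve} provides $S_{i+1}$ whenever $r_{i+1}\ge\sqrt h$.

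For the last index $i$ we have $r_i<4\sqrt h$. Thus also $\exc(R_i;x,k,r)\le Mr_i^{1+\beta}\le8Mr^{1+\beta}$ for $\sqrt h\le r\le r_i$. Hence $(x,k)$ is $C_2M$-good, and the induction is complete.\qed

\section{Concluding remarks}\label{sec:concl}

\subsection{The redistancing step}
The inf/sup-convolution redistancing of \cite{CDM} allows the choice $h\sim\e^2$ for two phases, and its analysis requires a $1$-Lipschitz input. This property fails at a junction. For instance, if $\lambda=0$, a direct computation shows that $\omega_{\ell m}=\frac34+\frac{\sqrt3}{2\pi}>1$ on the spine of the cone with three phases. This is why we measure distances to an interpolated partition, in the spirit of \cite{KN}. Other redistancing methods are covered by Theorem~\ref{th:main} to the extent that their error can be absorbed in $\zeta$. When $h\sim\e^2$, the grid breaks the symmetry of a junction at its own scale, and our argument gives no information.

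\subsection{Singularities and surface tensions}
Theorem~\ref{th:main} holds on any time interval on which a regular flow exists. In the presence of quadruple points this existence is a hypothesis, which we have not addressed. The theorem does not describe topological changes, such as the disappearance of a grain. We have also used in an essential way that all the surface tensions are equal, both for the stationarity of the cones and for Proposition~\ref{prop:max}.

\appendix
\section{A quadrature estimate}\label{app}
\begin{proof}[Proof of Lemma~\ref{lem:quad}]
By scaling we take $h=1$. If $g$ is a rapidly decaying function on $\R$ and $g''$ is a finite measure, the trapezoidal rule gives
\[
\Big|\e\sum_{j\in\e\Z}g(j)-\int g\Big|\le\e^2|g''|(\R).
\]
In $\R^N$ we apply this to one variable at a time. For the functions $K$ and $K(y)\,y\otimes y$ we find
\[
\e^N\sum_jK(j)=1+O(\e^2),\qquad\sum_jK^\e_j\,j\otimes j=2\,\mathrm{Id}+O(\e^2).
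\]
The interpolation only involves nodes $i$ with $|i-x|\le\sqrt N\e$. Since $K^\e$ is even and $K$ decays rapidly, (1) follows.

For (2), we subtract an affine function and assume that $u=0$ on $\overline B_\varrho(x)$. On each line, the second derivative of $u$ is a measure of bounded total variation. Hence, on a line at distance $b$ from $x$, the second derivative of $K(i-\cdot)u$ has total variation at most $C(1+b+\varrho)^{-N-1}$. Summing or integrating over the parallel lines, we get
\[
\Big|\e^N\sum_jK(i-j)u(j)-K*u(i)\Big|\le\frac{C\e^2}{1+\varrho}.
\]
Finally, $K*u$ and its second derivatives are bounded by $C/(1+\varrho)$ in $B_1(x)$. So the normalization of $K^\e$ and the interpolation produce errors of the same order.
\end{proof}

\end{document}
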